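\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}[theorem]{Main Theorem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}[section]
\newtheorem{fact}{Fact}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\rest}{\mathbin{\upharpoonright}}
\newcommand{\ba}{\mathbf{a}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\pcf}{pcf}

\title[Weakly first countable compact spaces]{On the character of weakly first countable compact spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Weakly first countable, Jakovlev space, $cs^*$-network, $q$-point, finite support iteration, singular cardinals hypothesis}
\subjclass[2020]{03E04, 03E17, 03E35, 54A20, 54A35, 54D30, 54D55}

\begin{document}

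\begin{abstract}
We prove that if $\aleph_\omega$ is a strong limit and $2^{\aleph_\omega}=\aleph_{\omega+2}$, then in a $ccc$ forcing extension every weakly first countable compact Hausdorff space is first countable. Together with Jakovlev's CH example, this shows that a question asked by Arhangel'ski\u{\i} in 1966 is independent of ZFC, relative to large cardinals. In the same extension every regular sequential $q$-space of countable $cs^*$-character is first countable.
\end{abstract}
\maketitle

\section{Introduction}

All spaces are Hausdorff. A space $X$ is {\it weakly first countable} if each $x\in X$ can be given a decreasing sequence $\langle C_k(x):k\in\omega\rangle$ of sets containing $x$, in such a way that $U\subseteq X$ is open exactly when for every $x\in U$ some $C_k(x)$ is contained in $U$. The sets $C_k(x)$ need not be neighborhoods of $x$. The Arens space shows that the property is weaker than first countability. Arhangel'ski\u{\i} introduced it in 1966 in \cite{Ar66} and asked the following.

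\begin{question}[Arhangel'ski\u{\i}]\label{Q:Arh}
Is every weakly first countable compact space first countable?
\end{question}

In \cite{Ja} Jakovlev constructed a counterexample from CH, and Malykhin later strengthened his result, again under CH (see \cite{AGJ}). In \cite{AGJ} Abraham, Gorelic and Juh\'asz showed that (i) $\mathfrak b=\mathfrak c$ suffices for a counterexample, and (ii) consistently there are weakly first countable compact spaces of cardinality greater than $\mathfrak c$. These results left open whether there is a counterexample in ZFC; see the problem survey of Juh\'asz and Soukup \cite{JS}. We show that there is none, provided large cardinals are consistent.

\begin{theorem}\label{t:independent}
If ZFC is consistent with a measurable cardinal $\kappa$ of Mitchell order $\kappa^{++}$, then the statement ``every weakly first countable compact space is first countable'' is independent of ZFC.
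\end{theorem}

Both hypotheses in Question~\ref{Q:Arh} can be weakened. A family $\mathcal P$ of subsets of $X$ is a {\it $cs^*$-network at $x$} if, for every neighborhood $U$ of $x$ and every sequence converging to $x$, some $P\in\mathcal P$ with $P\subseteq U$ contains infinitely many terms of the sequence. If there is a countable $cs^*$-network at each point, then $X$ has {\it countable $cs^*$-character}; such spaces were studied by Banakh and Zdomskyy in \cite{BZ}. Following Michael \cite{Mi}, $x$ is a {\it $q$-point} if it has neighborhoods $U_n$, $n\in\omega$, such that every sequence with $x_n\in U_n$ has a cluster point. A {\it $q$-space} is a space in which all points are $q$-points. Countably compact spaces and \v Cech-complete spaces are $q$-spaces. The next result is proved in Section~\ref{SectionMain}.

\begin{maintheorem}\label{MainTheorem}
Assume that $\aleph_\omega$ is a strong limit and $2^{\aleph_\omega}=\aleph_{\omega+2}$. There is a $ccc$ poset $\PP$ that forces $\mathfrak p>\aleph_\omega$, $\mathfrak c=\aleph_{\omega+2}$ and the following statement:
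\begin{enumerate}
\item[$(\star)$] if $x$ is a $q$-point of a regular sequential space and there is a countable $cs^*$-network at $x$, then $x$ has a countable local base.
\end{enumerate}
\end{maintheorem}

In Section~\ref{SectionConsequences} we deduce Theorem~\ref{t:independent} and the consequences below. The last of them concerns another notion of Arhangel'ski\u{\i} (\cite{Ar07}, see also \cite{Ta}). A locally compact space $X$ has a {\it countable core} if it is covered by open sets $U_n$, $n\in\omega$, such that every closed subset of $X$ contained in some $U_n$ is compact.

\begin{theorem}\label{t:consequences}
Assume $(\star)$. Then:
\begin{enumerate}
\item every regular weakly first countable $q$-space is first countable;
\item every weakly first countable compact space is first countable and has cardinality at most $\mathfrak c$;
\item every locally compact sequential space with a countable core is $\sigma$-compact.
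\end{enumerate}
\end{theorem}

By (i), the statement $(\star)$ implies $\mathfrak b<\mathfrak c$. So our model satisfies $\mathfrak p=\mathfrak b=\aleph_{\omega+1}$, and the hypothesis of (i) cannot be relaxed to $\mathfrak c\leq\mathfrak p^+$. Our proof uses the failure of the singular cardinals hypothesis, and we do not know if this can be avoided.

\begin{question}
Does a positive answer to Question~\ref{Q:Arh} have large cardinal strength?
\end{question}

\section{Preliminaries}\label{SectionPreliminaries}

We write $a\subseteq^* b$ when $a\setminus b$ is finite. A family $F\subseteq\mathcal P(\omega)$ has the {\it SFIP} if each finite subfamily has infinite intersection. A {\it pseudointersection} of $F$ is an infinite set $a$ such that $a\subseteq^* A$ for all $A\in F$. Thus $\mathfrak p>\lambda$ means that every family of size at most $\lambda$ with the SFIP has a pseudointersection.

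Until the end of Section~\ref{SectionMain} we set $\lambda=\aleph_\omega$ and $\nu=\aleph_{\omega+2}$, and we assume that in the ground model $V$ the cardinal $\lambda$ is a strong limit with $2^\lambda=\nu$.

\subsection{Topology}

Neighborhoods are not assumed to be open. A countably infinite set $a\subseteq X$ {\it converges} to $z$, written $z=\lim a$, if $a\subseteq^*U$ for every neighborhood $U$ of $z$. Recall that sequential spaces have countable tightness. The following lemma is well known.

\begin{lemma}\label{l:wfc}
A weakly first countable space $X$ is sequential, and $\{C_k(x):k\in\omega\}$ is a $cs^*$-network at $x$ for every $x\in X$.
\end{lemma}

\begin{proof}
Each neighborhood of $x$ contains some $C_k(x)$. If $A$ is not closed, then there is $x\notin A$ such that every $C_k(x)$ meets $A$. Points chosen from the sets $C_k(x)\cap A$ converge to $x$. Hence $X$ is sequential.

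It remains to see that a sequence converging to $x$ is eventually in $C_k(x)$. Otherwise let $S$ be the set of its terms outside $C_k(x)$, so that $x\in\overline S\setminus S$. The set $S\cup\{x\}$ is compact, so for each $y\notin S\cup\{x\}$ some $C_l(y)$ misses $S$. Since $C_k(x)$ also misses $S$, the set $S$ is closed, a contradiction.
\end{proof}

\subsection{Products of Cardinals}

Let $A=\{\aleph_n:0<n<\omega\}$, and for a regular cardinal $\theta$ let $\mathcal J_{<\theta}$ be the ideal of all $B\subseteq A$ with $\pcf(B)\subseteq\theta$. We need three theorems of Shelah (\cite{Sh}, see also \cite{AM}):
\begin{enumerate}
\item[(a)] every subset of $\prod A$ of size less than $\theta$ has an upper bound modulo $\mathcal J_{<\theta}$;
\item[(b)] $\mathcal J_{<\theta^+}$ is generated by $\mathcal J_{<\theta}$ together with a single set;
\item[(c)] if $\aleph_\omega$ is a strong limit, then $\max\pcf(A)=2^{\aleph_\omega}$.
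\end{enumerate}

\begin{lemma}\label{l:pcf}
There are uncountable regular cardinals $\lambda_0<\lambda_1<\cdots<\lambda$ such that, in every $ccc$ extension of $V$, each subset of $\prod_n\lambda_n$ of size at most $\lambda^+$ has an upper bound modulo finite.
\end{lemma}

\begin{proof}
The ideal $\mathcal J_{<\lambda^+}$ consists of the finite sets. By (b), $\mathcal J_{<\nu}$ is generated by the finite sets and one set $B$. By (c), $A\setminus B$ is infinite; let $\langle\lambda_n:n\in\omega\rangle$ enumerate it. Then (a) gives the conclusion in $V$.

Given a $ccc$ name for a sequence $\langle f_\beta:\beta<\lambda^+\rangle$ in $\prod_n\lambda_n$, let $g_\beta(n)<\lambda_n$ be the supremum of the countably many possible values of $f_\beta(n)$. A bound in $V$ for the functions $g_\beta$ is forced to bound the functions $f_\beta$.
\end{proof}

We fix these cardinals $\lambda_n$.

\subsection{The Iteration}\label{SubIteration}

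The poset $\PP=\PP_\nu$ is the usual finite support iteration that adds pseudointersections to families of size $\lambda$. We need an explicit presentation of it. At each stage $\eta<\nu$ we choose nice $\PP_\eta$-names $\langle\dot A^\eta_i:i<\lambda\rangle$ for subsets of $\omega$ which are forced to form a family with the SFIP. For $\xi\leq\nu$, a condition in $\PP_\xi$ is a finite function $p$ with $\dom p\subseteq\xi$ and
\[
p(\eta)=(t^p_\eta,e^p_\eta)\in 2^{<\omega}\times[\lambda]^{<\omega}.
\]
We call $t^p_\eta$ the {\it stem} of $p$ at $\eta$. We put $q\leq p$ if $\dom p\subseteq\dom q$ and, for every $\eta\in\dom p$, we have $t^p_\eta\subseteq t^q_\eta$, $e^p_\eta\subseteq e^q_\eta$, and
\[
q\rest\eta\Vdash_{\PP_\eta}k\in\dot A^\eta_i\quad\text{whenever } i\in e^p_\eta,\ k\geq|t^p_\eta|\text{ and }t^q_\eta(k)=1.
\]
Conditions whose stems agree on their common coordinates are compatible, so $\PP$ is $ccc$ by the $\Delta$-system lemma. The union of the generic stems at $\eta$ is the characteristic function of a pseudointersection $c_\eta$ of $\{A^\eta_i:i<\lambda\}$. By genericity the sets $c_\eta$ are pairwise distinct. Since $\nu$ is regular and $\nu^\lambda=\nu$, standard bookkeeping ensures that each family of size at most $\lambda$ with the SFIP in the final model is treated at some stage. Thus $\PP$ forces $\mathfrak p>\lambda$ and $\mathfrak c=\nu$. Fix a $\PP$-generic filter $G$.

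The {\it support} of a nice name for a subset of $\omega$ is the union of the domains of the conditions occurring in it; this is a countable set. Call $J\subseteq\nu$ {\it closed} if $J\in V$, $|J|=\lambda$, and $J$ contains the support of $\dot A^\eta_i$ for all $\eta\in J$ and $i<\lambda$. The union of two closed sets is closed. By the $ccc$, every subset of $\nu$ of size at most $\lambda$ in $V[G]$ is contained in a closed set. For closed $J$ let $\PP_J=\{p\in\PP:\dom p\subseteq J\}$, with the order inherited from $\PP$.

\begin{lemma}\label{l:projection}
Let $J$ be closed and $p,q\in\PP$.
\begin{enumerate}
\item If $r\in\PP_J$ and $r\leq p\rest J$, then $r\cup(p\rest(\nu\setminus J))$ extends $r$ and $p$.
\item If $q\leq p$, then $q\rest J\leq p\rest J$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) is immediate from the definition of the order, since a condition extends each of its restrictions.

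We prove (2) for $p,q\in\PP_\xi$ by induction on $\xi$. It is enough to show that if $\eta\in J\cap\xi$ and $q\rest\eta$ forces $k\in\dot A^\eta_i$, then so does $q\rest(J\cap\eta)$. Let $r\in\PP_\eta$ extend $q\rest(J\cap\eta)$. By induction $r\rest J\leq q\rest(J\cap\eta)$, so by (1) $r\rest J$ is compatible with $q\rest\eta$. Hence some $r'\in\PP_\eta$ extends both $r\rest J$ and a condition $d$ with $(\check k,d)\in\dot A^\eta_i$. As $J$ is closed, $d\in\PP_J$. By induction $r'\rest J$ extends $r\rest J$ and $d$. By (1), $r$ and $r'\rest J$ have a common extension in $\PP_\eta$, and it forces $k\in\dot A^\eta_i$. Since $r$ was arbitrary, we are done.
\end{proof}

So $p\mapsto p\rest J$ is a projection, and $G_J=G\cap\PP_J$ is $\PP_J$-generic. We write $V_J=V[G_J]$. The filter $G$ is generic over $V_J$ for the quotient $\PP/G_J=\{p\in\PP:p\rest J\in G_J\}$. Every subset of $\omega$ in $V[G]$ belongs to some $V_J$.

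\begin{lemma}\label{l:centered}
Let $J$ be closed. In $V_J$, every $D\subseteq\PP/G_J$ of size at most $\lambda$ is the union of countably many sets that are centered in $\PP/G_J$.
\end{lemma}

\begin{proof}
Work in $V_J$. The sets $c_\eta$, $\eta\in J$, show that $\mathfrak c\geq\lambda$. Let $I=\bigcup_{p\in D}\dom p\setminus J$ and give $2^{<\omega}$ the discrete topology. By the Hewitt--Marczewski--Pondiczery theorem, $(2^{<\omega})^I$ has a countable dense set $\{f_j:j\in\omega\}$. Then $D$ is covered by the sets
\[
D_j=\{p\in D: t^p_\eta=f_j(\eta)\text{ for all }\eta\in\dom p\setminus J\}.
\]
Given finitely many members of $D_j$, take $r\in G_J$ below their restrictions to $J$. At each coordinate $\eta\notin J$ that one of them uses, add to $r$ the stem $f_j(\eta)$ and the union of their sets $e^p_\eta$. The result is a common extension in $\PP/G_J$.
\end{proof}

The next lemma is an interpolation property of the kind familiar from work on the weak Freese--Nation property in Cohen extensions (see \cite{FKS}). What matters is that the family it provides does not depend on $J$.

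\begin{lemma}\label{l:interpolation}
Let $L\subseteq K$ be closed and let $b\in V_K$ be a subset of $\omega$. In $V[G]$ there is a family $\mathcal W(b,L,K)\subseteq\mathcal P(\omega)\cap V_L$ of at most $\lambda$ supersets of $b$ with the following property. If $J$ is closed, $J\cap K=L$, $O\in \mathcal P(\omega)\cap V_J$ and $b\subseteq^*O$, then $W\subseteq^*O$ for some $W\in\mathcal W(b,L,K)$.
\end{lemma}

\begin{proof}
Fix a nice $\PP_K$-name $\dot b$ for $b$. For $p\in G_K$ let
\[
W_p=\{k\in\omega:\exists r\in\PP_K\ (r\leq p,\ r\rest L\in G_L\text{ and }r\Vdash k\in\dot b)\}.
\]
Then $W_p\in V_L$ and $b\subseteq W_p$. Put $\mathcal W(b,L,K)=\{W_p:p\in G_K\}$.

Let $J$ and $O$ be as in the statement, and let $\dot O$ be a nice $\PP_J$-name for $O$. Choose $m\in\omega$ and $p\in G$ forcing $\dot b\setminus m\subseteq\dot O$. We claim that $W_{p\rest K}\setminus m\subseteq O$. Suppose that $k\geq m$, that $r$ witnesses $k\in W_{p\rest K}$, and that $k\notin O$. Take $q\in G_J$ below $p\rest J$ and $r\rest L$ such that $q\Vdash k\notin\dot O$, and let
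\[
s=q\cup\bigl(r\rest(K\setminus J)\bigr)\cup\bigl(p\rest(\nu\setminus(J\cup K))\bigr).
\]
Since $r\rest J=r\rest L$, Lemma~\ref{l:projection}(1) shows that $s$ extends $q$ and $r$. So $s$ extends $p\rest J$ and $p\rest K$. It agrees with $p$ on the other coordinates, hence $s\leq p$. But $s$ forces $k\in\dot b\setminus\dot O$, contrary to the choice of $p$.
\end{proof}

\section{The main result}\label{SectionMain}

In this section we work in $V[G]$ unless we say otherwise. Fix a filter $\mathcal N$ on $\omega$ containing the cofinite sets, and a countable family $\mathcal C\subseteq\mathcal P(\omega)$ such that $\mathcal C\cup\mathcal N$ has the SFIP. In the application $\mathcal N$ will be the trace of a neighborhood filter on a countable set.

\begin{definition}
A family $F\subseteq\mathcal P(\omega)$ is {\it admissible} if $\mathcal C\subseteq F$, $|F|\leq\lambda$ and $F\cup\mathcal N$ has the SFIP. A {\it selector} is a function $\Phi$ that assigns to each admissible $F$ a sequence $\langle\Phi(F,i):i\in\omega\rangle$ of pseudointersections of $F$, so that for every $O\in\mathcal N$ there is $i$ with $\Phi(F,i)\subseteq^*O$.
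\end{definition}

Thus each member of $\mathcal N$ almost contains {\it one} of the selected sets. We will show that, along a suitable sequence of families, it eventually meets {\it all} of them.

\begin{theorem}\label{t:selector}
For every selector $\Phi$ there are admissible families $F_0\subseteq F_1\subseteq\cdots$ such that each $O\in\mathcal N$ satisfies the following for all but finitely many $n$: the set $O\cap\Phi(F_n,i)$ is infinite for every $i\in\omega$.
\end{theorem}

Fix a selector $\Phi$. The plan is to build, for each $n$, a chain of $\lambda_n$ candidates for $F_n$, so that a given $O\in\mathcal N$ rules out only boundedly many of them. We then show that $\lambda^+$ many sets account for all these bounds, and apply Lemma~\ref{l:pcf}.

\begin{definition}
Let $\mu<\lambda$ be an uncountable regular cardinal. An {\it array} of length $\mu$ is a family $\ba=\langle a_{\alpha,i}:\alpha<\mu,\ i\in\omega\rangle$ of infinite subsets of $\omega$. A subset of $\mu\times\omega$ is {\it cofinal} if its projection to $\mu$ is unbounded. A set $Z\subseteq\omega$ is {\it $\ba$-small} if $\{(\alpha,i):Z\cap a_{\alpha,i}\text{ is finite}\}$ is cofinal. For $S\subseteq\PP\times\mu\times\omega$ we put
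\[
S^G=\{(\alpha,i):\exists q\in G\ (q,\alpha,i)\in S\},\qquad
W(S,\ba)=\bigcup_{(\alpha,i)\in S^G}a_{\alpha,i}.
\]
\end{definition}

Finite sets are $\ba$-small, but the $\ba$-small sets need not be closed under unions. If $Z$ is $\ba$-small then, as $\mu$ has uncountable cofinality, there is $m\in\omega$ such that $\{(\alpha,i):Z\cap a_{\alpha,i}\subseteq m\}$ is cofinal.

\begin{lemma}\label{l:codes}
Let $J$ be closed and $\PP_J=\bigcup_{j\in\omega}R_j$, where $\langle R_j:j\in\omega\rangle\in V$. Let $\ba\in V_J$ be an array of length $\mu$ and let $Z\in V_J$ be $\ba$-small. Then there are $j\in\omega$ and $S\subseteq R_j\times\mu\times\omega$ in $V$ such that $S^G$ is cofinal and $Z\cap W(S,\ba)$ is finite.
\end{lemma}

\begin{proof}
Choose $m$ such that $E=\{(\alpha,i):Z\cap a_{\alpha,i}\subseteq m\}$ is cofinal, and let $\dot E$ be a $\PP_J$-name for $E$. In $V$, let $S_j$ consist of all $(q,\alpha,i)$ such that $q\in R_j$ and $q\Vdash(\alpha,i)\in\dot E$. Since $E=\bigcup_jS_j^G$, some $S_j^G$ is cofinal. Also $Z\cap W(S_j,\ba)\subseteq m$.
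\end{proof}

The next two lemmas extend an argument of Barriga-Acosta and Dow \cite[Lemma 3.1]{BD}. They diagonalize increasing pieces of an ultrafilter by $\omega_1$ convergent sequences, observe that every uncountable union of these sequences lies in the ultrafilter, and use property K of a quotient forcing to preserve the convergence of their limits; see also Dow and Hart \cite{DH}. We have to treat several arrays of different lengths at once. The property that we preserve is a relative of the strong Luzin property in \cite{RS}.

\begin{lemma}\label{l:preserve}
Let $J$ be closed and let $\mathcal A\subseteq V_J$ be a finite set of arrays. Call a set small if it is $\ba$-small for some $\ba\in\mathcal A$. If $\omega$ is not a finite union of small sets from $V_J$, then it is not a finite union of small sets from $V[G]$.
\end{lemma}

\begin{proof}
Suppose that $\omega=\bigcup_{l<r}Z_l$, where $Z_l$ is $\ba^l$-small and $\ba^l\in\mathcal A$ has length $\mu_l$. The arrays $\ba^l$ need not be distinct. Choose $\PP/G_J$-names $\dot Z_l\in V_J$ for these sets. There are $m\in\omega$ and $p\in G$ such that $p$ forces that the $\dot Z_l$ cover $\omega$ and that $\{(\alpha,i):\dot Z_l\cap a^l_{\alpha,i}\subseteq m\}$ is cofinal for each $l<r$.

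Work in $V_J$, and order $D=\prod_{l<r}\mu_l$ coordinatewise. For each $d\in D$ choose $p_d\leq p$ in $\PP/G_J$ and sets $b^l_d$, $l<r$, such that
\[
b^l_d\in\{a^l_{\alpha,i}:\alpha\geq d(l),\ i\in\omega\}
\quad\text{and}\quad
p_d\Vdash\dot Z_l\cap b^l_d\subseteq m.
\]
Every countable subset of $D$ has an upper bound, so in any partition of $D$ into countably many pieces one piece is cofinal in $D$. By Lemma~\ref{l:centered} there is therefore a cofinal $T\subseteq D$ such that $\{p_d:d\in T\}$ is centered.

Let $W_l=\bigcup_{d\in T}b^l_d$. The set $\omega\setminus W_l$ belongs to $V_J$ and is $\ba^l$-small. The finite set $m$ is small too. By hypothesis there is $k\geq m$ in $\bigcap_{l<r}W_l$. Choose $d_l\in T$ with $k\in b^l_{d_l}$. A common extension of the conditions $p_{d_l}$ forces that $k$ lies in no $\dot Z_l$. This contradicts the choice of $p$.
\end{proof}

\begin{lemma}\label{l:onearray}
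Let $u\supseteq\mathcal N$ be an ultrafilter, $F\subseteq u$ an admissible family, $I$ a closed set and $\mu<\lambda$ an uncountable regular cardinal. There are a closed $J\supseteq I$ and an increasing sequence $\langle F_\alpha:\alpha<\mu\rangle$ of admissible families, with $F\subseteq F_\alpha\subseteq u$, such that
\begin{enumerate}
\item the array $\ba=\langle\Phi(F_\alpha,i):\alpha<\mu,\ i\in\omega\rangle$ belongs to $V_J$;
\item no $\ba$-small set in $V_J$ belongs to $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every family of size at most $\lambda$ between $F$ and $u$ is admissible. Fix names $\dot u,\dot F,\dot\Phi$ and a condition $p\in G$ forcing that $\dot F\subseteq\dot u$, that $|\dot F|\leq\lambda$, and that $\dot\Phi$ assigns an $\omega$-sequence of subsets of $\omega$ to every family of size at most $\lambda$ between $\dot F$ and $\dot u$.

Work in $V$. By recursion on $\alpha<\mu$ we define closed sets $J_\alpha$, sets $R_{\alpha,j}$ and $\mathcal S_\alpha$, and names $\dot F_\alpha$ and $\dot a_{\alpha,i}$. Let $J_\alpha$ be a closed set that contains $I$, the earlier sets $J_\gamma$, and the supports of all $\dot a_{\gamma,i}$ with $\gamma<\alpha$. Write $\PP_{J_\alpha}=\bigcup_{j\in\omega}R_{\alpha,j}$, where $|R_{\alpha,j}|\leq\mu+\aleph_j$ and $R_{\gamma,j}\subseteq R_{\alpha,j}$ for all $\gamma<\alpha$. Put
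\[
\mathcal S_\alpha=\bigcup_{j\in\omega}[R_{\alpha,j}\times\alpha\times\omega]^{\leq\omega}.
\]
Since $\lambda$ is a strong limit, $|\mathcal S_\alpha|\leq\lambda$. For $S\in\mathcal S_\alpha$ let $\dot W_S$ name the union of the sets $\dot a_{\gamma,i}$ with $(\gamma,i)\in S^{\dot G}$; this involves only names that are already defined. Let $\dot F_\alpha$ be a name for
\[
\dot F\cup\bigl(\dot u\cap\{\omega\setminus\dot W_S:S\in\mathcal S_\alpha\}\bigr),
\]
and choose nice names $\dot a_{\alpha,i}$ such that $p\Vdash\dot a_{\alpha,i}=\dot\Phi(\dot F_\alpha,i)$. This completes the recursion. Let $J=\bigcup_\alpha J_\alpha$ and $R_j=\bigcup_\alpha R_{\alpha,j}$. Then $J$ is closed and $\PP_J=\bigcup_jR_j$.

Return to $V[G]$. The families $F_\alpha$ are admissible and increasing. Item (1) holds because $\langle\dot a_{\alpha,i}:\alpha<\mu,\ i\in\omega\rangle$ is a family of $\PP_J$-names that lies in $V$.

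For (2), let $Z\in V_J$ be $\ba$-small. Take $j$ and $S$ from Lemma~\ref{l:codes}, and let $W=W(S,\ba)$. Countably many triples of $S$ suffice to witness the membership of all elements of $W$. So by the $ccc$ there is a countable $S'\subseteq S$ in $V$ with $W(S',\ba)=W$. Then $S'\in\mathcal S_\alpha$ for some $\alpha<\mu$. If $\omega\setminus W$ were in $u$, it would be in $F_\gamma$ for all $\gamma\geq\alpha$. Then $W\cap a_{\gamma,i}$ would be finite for all $\gamma\geq\alpha$ and all $i$, which is impossible because $S^G$ is cofinal. Hence $W\in u$. Since $u$ is free and $Z\cap W$ is finite, $Z\notin u$.
\end{proof}

\begin{lemma}\label{l:arrays}
There are admissible families $F^n_\alpha$ \textup{(}$n\in\omega$, $\alpha<\lambda_n$\textup{)}, increasing with the lexicographic order of $(n,\alpha)$, a closed set $K_0$, and an ultrafilter $u\supseteq\mathcal N\cup\mathcal C$ such that, for every $n$,
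\begin{enumerate}
\item the array $\ba^n=\langle\Phi(F^n_\alpha,i):\alpha<\lambda_n,\ i\in\omega\rangle$ belongs to $V_{K_0}$;
\item no $\ba^n$-small set belongs to $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
We recursively define ultrafilters $u_n$, closed sets $J^n$ and the families $F^n_\alpha$. Start with any ultrafilter $u_0\supseteq\mathcal N\cup\mathcal C$ and any closed set $J^0$. At step $n$ we assume that $u_n$ contains $\mathcal N$ and the family
\[
F=\mathcal C\cup\bigcup\{F^l_\alpha:l<n,\ \alpha<\lambda_l\},
\]
and that $\ba^l\in V_{J^n}$ for $l<n$. Apply Lemma~\ref{l:onearray} to $u_n$, $F$, $J^n$ and $\lambda_n$. This gives $J^{n+1}\supseteq J^n$ and $\langle F^n_\alpha:\alpha<\lambda_n\rangle$.

We also assume inductively that $u_n$ contains no $\ba^l$-small set for $l<n$. Then no set in $V_{J^{n+1}}$ that is small for one of $\ba^0,\dots,\ba^n$ belongs to $u_n$. So finitely many such sets never cover $\omega$. By Lemma~\ref{l:preserve} the same is true of the small sets in $V[G]$. Hence there is an ultrafilter $u_{n+1}$ that contains no $\ba^l$-small set for $l\leq n$.

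By the definition of a selector, the complement of each member of $\mathcal N$ is $\ba^n$-small. So is the complement of each member of $F^n_\alpha$, because these families increase. Therefore $u_{n+1}$ contains $\mathcal N$ and every $F^n_\alpha$, and the recursion continues.

Finally, let $K_0$ be a closed set containing every $J^n$. We have shown that $\omega$ is not covered by finitely many sets each of which is small for some $\ba^n$. So some ultrafilter $u$ satisfies (2). As in the last paragraph, $u\supseteq\mathcal N\cup\mathcal C$.
\end{proof}

Fix the objects given by Lemma~\ref{l:arrays}. From now on a set is {\it small} if it is $\ba^n$-small for some $n$.

\begin{lemma}\label{l:net}
There is a family $\mathcal W\subseteq\mathcal P(\omega)$ of size at most $\lambda^+$, with no small members, such that for every $O\in\mathcal N$ some $W\in\mathcal W$ satisfies $W\subseteq^*O$.
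\end{lemma}

\begin{proof}
For each closed $K\supseteq K_0$, fix in $V$ a decomposition $\PP_K=\bigcup_jR_j$ with $|R_j|\leq\aleph_j$. Let $H(K)$ consist of the members of $\mathcal C$ and of all sets $W(S,\ba^n)$, where $n,j\in\omega$, $S\in V$, $S\subseteq R_j\times\lambda_n\times\omega$, and $S^G$ is cofinal in $\lambda_n\times\omega$. Since $\lambda$ is a strong limit in $V$, we have $|H(K)|\leq\lambda$. The complement of each such $W(S,\ba^n)$ is small, so $H(K)\subseteq u$. Hence $H(K)$ is admissible. By Lemma~\ref{l:codes}, every small set in $V_K$ has finite intersection with some member of $H(K)$. It follows that
\begin{equation}\label{eq:notsmall}
\text{no small set in $V_K$ contains a pseudointersection of $H(K)$.}
\end{equation}

Starting with $K_0$, choose an increasing sequence $\langle K_\beta:\beta<\lambda^+\rangle$ of closed sets such that
\[
b_{\beta,i}:=\Phi(H(K_\beta),i)\in V_{K_{\beta+1}}\quad\text{for all }i\in\omega.
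\]
At a limit step take any closed set containing the earlier ones. Each $K_\beta$ is in $V$; we do not need the sequence to be in $V$. With the notation of Lemma~\ref{l:interpolation}, let
\[
\mathcal W=\bigcup\{\mathcal W(b_{\beta,i},K_\beta,K_{\beta+1}):\beta<\lambda^+,\ i\in\omega\}.
\]
Then $|\mathcal W|\leq\lambda^+$. A member of $\mathcal W(b_{\beta,i},K_\beta,K_{\beta+1})$ lies in $V_{K_\beta}$ and contains $b_{\beta,i}$, so by \eqref{eq:notsmall} it is not small.

Let $O\in\mathcal N$ and choose a closed set $I$ with $O\in V_I$. The $\lambda^+$ sets $K_{\beta+1}\setminus K_\beta$ are pairwise disjoint and $|I|=\lambda$, so there is $\beta$ such that $I$ misses $K_{\beta+1}\setminus K_\beta$. The set $J=I\cup K_\beta$ is closed, $O\in V_J$, and $J\cap K_{\beta+1}=K_\beta$. Since $\Phi$ is a selector, $b_{\beta,i}\subseteq^*O$ for some $i$. Lemma~\ref{l:interpolation} now gives $W\in\mathcal W$ with $W\subseteq^*O$.
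\end{proof}

\begin{proof}[Proof of Theorem \ref{t:selector}]
Let $\mathcal W$ be as in Lemma~\ref{l:net}. No $W\in\mathcal W$ is $\ba^n$-small, so there is $s_W(n)<\lambda_n$ such that $W\cap\Phi(F^n_\alpha,i)$ is infinite for all $\alpha\geq s_W(n)$ and all $i$. By Lemma~\ref{l:pcf} there is $s\in\prod_n\lambda_n$ such that, for each $W\in\mathcal W$, we have $s_W(n)\leq s(n)$ for all but finitely many $n$. Put $F_n=F^n_{s(n)}$. These families are admissible and increasing.

Given $O\in\mathcal N$, take $W\in\mathcal W$ with $W\subseteq^*O$. Whenever $s_W(n)\leq s(n)$, the set $O\cap\Phi(F_n,i)$ is infinite for every $i$.
\end{proof}

We now turn to the topology.

\begin{proof}[Proof of Main Theorem \ref{MainTheorem}]
We saw in Subsection~\ref{SubIteration} that $\PP$ is $ccc$ and forces $\mathfrak p>\lambda$ and $\mathfrak c=\nu$. In $V[G]$, let $X$ be a regular sequential space. Let $x\in X$ be a $q$-point, as witnessed by neighborhoods $U_0\supseteq U_1\supseteq\cdots$, and let $\mathcal P=\{P_j:j\in\omega\}$ be a $cs^*$-network at $x$. We may assume that $\mathcal P$ is closed under finite unions and that $\{x\}\in\mathcal P$.

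Suppose that $x$ has no countable local base. Then $x$ has a neighborhood $U^*$ such that no member of $\mathcal P$ contained in $U^*$ is a neighborhood of $x$. Let $\{x\}=Q_0\subseteq Q_1\subseteq\cdots$ be a cofinal sequence in $\{P\in\mathcal P:P\subseteq U^*\}$. For every $n$ we have $x\in\overline{X\setminus Q_n}$. By countable tightness there is a countable $N\subseteq X\setminus\{x\}$ such that $x\in\overline{N\setminus Q_n}$ for all $n$. The set $N$ is infinite, and we identify it with $\omega$. Put
\begin{align*}
\mathcal N&=\{N\cap U:U\text{ is a neighborhood of }x\},\\
\mathcal C&=\{(N\cap U_n)\setminus Q_n:n\in\omega\}.
\end{align*}
Then $\mathcal N$ is a filter containing the cofinite subsets of $N$, and $\mathcal C\cup\mathcal N$ has the SFIP.

\begin{fact}\label{f:converge}
Every pseudointersection $c$ of $\mathcal C$ has an infinite convergent subset, and no infinite subset of $c$ converges to $x$.
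\end{fact}

Choose distinct points $x_n\in c\cap U_n$, and let $y$ be a cluster point of this sequence. The set $\{x_n:n\in\omega\}\setminus\{y\}$ is not closed, so some sequence in it converges to a point outside it. The range of that sequence is an infinite convergent subset of $c$. Next, $c$ has finite intersection with every $Q_n$, hence with every member of $\mathcal P$ contained in $U^*$. As $\mathcal P$ is a $cs^*$-network at $x$, no infinite subset of $c$ converges to $x$. This proves Fact~\ref{f:converge}.

\medskip
For admissible $F$, let $\Sigma(F)$ be the set of convergent pseudointersections of $F$. For $y,z\in X$ write $y\equiv_nz$ if $y$ and $z$ belong to the same sets among $P_0,\dots,P_{n-1}$.

\begin{fact}\label{f:selector}
There is a selector $\Phi$ such that, for each admissible $F$, all the sets $\Phi(F,i)$ belong to $\Sigma(F)$, and for every $a\in\Sigma(F)$ and $n\in\omega$ there is $i$ with $\lim\Phi(F,i)\equiv_n\lim a$.
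\end{fact}

Let $F$ be admissible and let $U$ be a closed neighborhood of $x$. Since $\mathfrak p>\lambda$, the family $F\cup\{N\cap U\}$ has a pseudointersection. By Fact~\ref{f:converge} it has a convergent one, and the limit lies in $U$. Since $X$ is regular, this shows that $x$ is in the closure of $\{\lim a:a\in\Sigma(F)\}$. By countable tightness there is a countable $\Sigma'\subseteq\Sigma(F)$ such that $x$ is in the closure of $\{\lim a:a\in\Sigma'\}$. Each open neighborhood of $x$ contains $\lim a$ for some $a\in\Sigma'$, and so it almost contains $a$.

Each relation $\equiv_n$ has finitely many classes. For every $n$ and every $\equiv_n$-class that contains the limit of a member of $\Sigma(F)$, add one such member to $\Sigma'$. Let $\langle\Phi(F,i):i\in\omega\rangle$ enumerate the resulting countable set. This proves Fact~\ref{f:selector}.

\medskip
Apply Theorem~\ref{t:selector} to this selector to obtain $F_0\subseteq F_1\subseteq\cdots$. The union $F_\omega=\bigcup_nF_n$ is admissible, so we can choose $a\in\Sigma(F_\omega)$. Let $z=\lim a$. By Fact~\ref{f:converge}, $z\neq x$. For each $n$ we have $a\in\Sigma(F_n)$, so there is $i_n$ such that
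\[
z_n:=\lim\Phi(F_n,i_n)\equiv_nz.
\]

Let $U$ be a closed neighborhood of $x$. For all but finitely many $n$ the set $U\cap\Phi(F_n,i_n)$ is infinite, and then $z_n\in U$. By regularity, $\langle z_n:n\in\omega\rangle$ converges to $x$. Since $X\setminus\{z\}$ is a neighborhood of $x$, there is $j$ such that $z\notin P_j$ and $z_n\in P_j$ for infinitely many $n$. For any such $n>j$ this contradicts $z_n\equiv_nz$.
\end{proof}

\section{Weak First Countability and Countable Cores}\label{SectionConsequences}

It remains to derive the other two theorems stated in the introduction.

\begin{proof}[Proof of Theorem \ref{t:consequences}]
Item (1) follows from $(\star)$ and Lemma~\ref{l:wfc}. A compact space is a regular $q$-space, and a first countable compact space has cardinality at most $\mathfrak c$ by Arhangel'ski\u{\i}'s theorem \cite{Ar69}. This gives (2).

For (3) we use the connection, found in \cite{Ar07}, between countable cores and one-point compactifications. Let the open sets $U_n$ witness that $X$ has a countable core. We may assume that $X$ is not compact.

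We may also assume that the $U_n$ increase. Indeed, let $U$ and $U'$ be open sets each of which contains no non-compact closed subset of $X$, and let $A\subseteq U\cup U'$ be closed. Then $A\setminus U$ is compact, so it lies in an open set $B$ with compact closure. The closed set $A\setminus B\subseteq U$ is compact as well, and hence $A$ is compact.

Let $Y=X\cup\{\infty\}$ be the one-point compactification and put $C_n=Y\setminus U_n$. Each compact subset of $X$ lies in some $U_n$, so each neighborhood of $\infty$ contains some $C_n$. The range of a sequence in $X$ converging to $\infty$ is closed in $X$ and not compact, so it is not contained in any $U_n$. Applying this to subsequences, we see that a sequence converging to $\infty$ is eventually in each $C_n$. Thus $\{C_n:n\in\omega\}$ is a $cs^*$-network at $\infty$.

To see that $Y$ is sequential, let $A\subseteq Y$ be sequentially closed. Then $A\cap X$ is closed in $X$. If $\infty\in A$, it follows that $A$ is closed. If $\infty\notin A$, then $A$ misses some $C_n$, since otherwise it would contain a sequence converging to $\infty$. In this case $A$ is compact.

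By $(\star)$ the point $\infty$ has a countable local base in $Y$. Therefore $X$ is $\sigma$-compact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:independent}]
Under CH there is a weakly first countable compact space that is not first countable \cite{Ja}. For the other direction, a model in which $\aleph_\omega$ is a strong limit and $2^{\aleph_\omega}=\aleph_{\omega+2}$ was obtained by Magidor \cite{Ma} from a supercompact cardinal, and by Gitik \cite{Gi}, building on work of Woodin, from a measurable cardinal $\kappa$ of Mitchell order $\kappa^{++}$. By Main Theorem~\ref{MainTheorem} and Theorem~\ref{t:consequences}(2), such a model has a forcing extension in which every weakly first countable compact space is first countable.
\end{proof}

\end{document}
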